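\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathtools,esint,hyperref}
\usepackage[margin=3cm]{geometry}

\newtheorem{theoremA}{Theorem}
\renewcommand{\thetheoremA}{\Alph{theoremA}}
\newtheorem{lemmaA}[theoremA]{Lemma}
\newtheorem{propositionA}[theoremA]{Proposition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cB}{\mathcal B}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\newcommand{\SL}{\mathrm{SL}(n)}
\newcommand{\GL}{\mathrm{GL}^+(n)}
\newcommand{\dx}{\,dx}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\cof}{cof}

\title[Lipschitz minimizers in incompressible elasticity]{Partial regularity of Lipschitz minimizers in incompressible elasticity}
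\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that Lipschitz local minimizers of strongly quasiconvex energies under the constraint $\det Du=1$ are of class $C^{1,\beta}$ outside a closed null set, in dimensions two and three. This removes the non-degeneracy hypothesis from a planar theorem of Evans and Gariepy and extends that theorem to space. The same holds under the constraint $\det Du>0$ if the Jacobian of the minimizer is locally bounded away from zero. The singular set has locally less than full Hausdorff dimension. The energy density may be merely $\alpha$-H\"older continuous in the position and in the deformation, and we reach the optimal exponent $\beta=\frac{\alpha}{2-\alpha}$.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the interior regularity of energy minimizers in nonlinear elasticity, in the dimensions $n=2$ and $n=3$. A deformation of an open set $\Omega\subset\R^n$ is a map $u\colon\Omega\to\R^n$, and its energy in $B\subset\Omega$ is
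\[
\mathcal E[u;B]\coloneqq\int_B W(x,u,Du)\dx .
\]
Matter can be neither crushed nor turned inside out, so $Du$ is confined to a set $\cG$ of matrices. We treat the \emph{incompressible} and the \emph{compressible} case, which are respectively
\[
\cG=\SL=\{z:\det z=1\}\qquad\text{and}\qquad \cG=\GL=\{z:\det z>0\}.
\]
For coercive polyconvex densities, minimizers exist by the work of Ball \cite{Ball77}. Their regularity is a long-standing open problem, see \cite{Ball02}.

Without a constraint on the determinant, the basic result is the following.

\begin{theoremA}[\cite{Evans,AF}]\label{thm_A}
Let $W=W(z)$ be of class $C^2$ on the space of all matrices, of $p$-growth with $p\ge2$, and strongly quasiconvex. Then the gradient of every unconstrained local minimizer is locally H\"older continuous outside a closed null set.
\end{theoremA}

For densities that are $\alpha$-H\"older continuous in $(x,u)$ the optimal exponent is $\frac{\alpha}{2-\alpha}$, see \cite{Phillips,GG,Hamburger,SS}. For Lipschitz minimizers the singular set has dimension less than $n$ by \cite{KM}; see also \cite{DKMS} for recent work on this set. Singularities occur even for smooth strongly polyconvex densities in the plane \cite{GT}.

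The proof of Theorem~\ref{thm_A} tests minimality with an interpolation $\ell+\zeta(u-\ell)$ between $u$ and an affine map $\ell$. Such a map does not satisfy $\det =1$, and its determinant need not be positive even if $u$ is bi-Lipschitz. The Euler--Lagrange system is no substitute, since it can have Lipschitz solutions that are nowhere $C^1$ \cite{MS,Sz}. The closest result under a constraint is due to Evans and Gariepy. We state it informally.

\begin{theoremA}[\cite{EG}]\label{thm_B}
Let $n=2$, let $W=W(z)$ be smooth and strongly quasiconvex, and let $u$ be a Lipschitz minimizer among area-preserving maps. If $Du$ satisfies in addition a pointwise non-degeneracy condition, then $u$ is partially $C^{1,\beta}$-regular.
\end{theoremA}

The extra condition is of the type $\partial_1u^1\ge c>0$ almost everywhere, and it allows one to resolve the constraint by a change of variables that is special to the plane. It does not follow from the smallness of any integral excess. Other conditional results in the plane assume more regularity of the solution or of the pressure \cite{BOP,CK}, or an equi-integrability property \cite{Foss}. To our knowledge, it has remained open whether Theorem~\ref{thm_B} holds without the non-degeneracy condition, and whether it has a counterpart in three dimensions. We answer both questions affirmatively.

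Let $W\colon\Omega\times\R^n\times\GL\to\R$ be continuous together with $D_zW$ and $D^2_zW$. (A density given only on $\SL$ is extended by composing it with $z\mapsto(\det z)^{-1/n}z$.) We fix $\alpha\in(0,1)$ and assume that for all compact sets $Q\subset\Omega\times\R^n$ and $\cK\subset\GL$ there are $L,\nu>0$ with the following properties. First,
\begin{equation}\label{W1}
|W(x,y,z)-W(x',y',z)|+|D_zW(x,y,z)-D_zW(x',y',z)|\le L\big(|x-x'|+|y-y'|\big)^\alpha
\end{equation}
for $(x,y),(x',y')\in Q$ and $z\in\cK$. Second, $W$ is strongly quasiconvex relative to $\cG$, that is,
\begin{equation}\label{W2}
\int_B\big(W(x_0,y_0,Dh)-W(x_0,y_0,A)\big)\dx\ge\nu\int_B|Dh-A|^2\dx
\end{equation}
whenever $(x_0,y_0)\in Q$, $B$ is a ball, $A\in\cK\cap\cG$, and $h$ is Lipschitz with $h(x)=Ax$ on $\partial B$ and $Dh\in\cK\cap\cG$ almost everywhere. Condition \eqref{W2} holds for the sum of a positive multiple of $|z|^2$ and any polyconvex density. It thus covers the neo-Hookean and Mooney--Rivlin materials. Nothing is assumed about $W$ as $|z|\to\infty$ or $\det z\to0$.

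We call $u$ a \emph{Lipschitz local minimizer} if it is locally Lipschitz, $Du$ takes values locally in a compact subset of $\cG$, and $\mathcal E[u;B]\le\mathcal E[v;B]$ for every ball $B\Subset\Omega$ and every Lipschitz map $v$ with $v=u$ on $\partial B$ whose gradient lies in a compact subset of $\cG$. In the incompressible case, every locally Lipschitz map that minimizes the energy in a Sobolev class is of this kind. In the compressible case, the definition also requires $\det Du$ to be locally bounded away from zero. Our main result reads as follows.

\begin{theorem}\label{thm_main}
Let $n\in\{2,3\}$, let $\cG=\SL$ or $\cG=\GL$, and let $W$ satisfy \eqref{W1} and \eqref{W2}. Let $u$ be a Lipschitz local minimizer, and let $\Sigma$ be the set of points at which $u$ is not differentiable. Then $\Sigma$ is relatively closed in $\Omega$,
\[
u\in C^{1,\frac{\alpha}{2-\alpha}}_{\rm loc}(\Omega\setminus\Sigma;\R^n),
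\]
and $\Sigma\cap\Omega''$ has Hausdorff dimension less than $n$ for every $\Omega''\Subset\Omega$.
\end{theorem}

The exponent cannot be improved, see Example~\ref{ex}. If $W$ depends only on $z$, then every $\alpha<1$ is allowed, and $Du$ is H\"older continuous off $\Sigma$ with every exponent less than one.

As in Theorem~\ref{thm_B}, the Lipschitz bound is a hypothesis. We do not prove it, and partial regularity of minimizers that merely have finite energy is not settled here. The restriction on $n$ enters only through Theorem~\ref{thm_smooth} below.

Let us describe the proof. Its treatment of the H\"older dependence follows the work of Beck, Cinti and Seis \cite{BCS} on isoperimetric sets with H\"older densities. They start from a minimizer that is known to be Lipschitz but has no Euler--Lagrange equation. They compare it with a function that satisfies the volume constraint exactly and is adapted to the frozen energy. The H\"older dependence on the unknown then costs only a power of the distance between the two, which is absorbed by the inequalities of Poincar\'e and Young. This last step goes back to \cite{GG} and produces the exponent $\frac{\alpha}{2-\alpha}$.

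In \cite{BCS} the constraint is a single scalar equation. Here it holds at every point, and the main task is to find comparison maps at all. Proposition~\ref{prop_comp} shows that an arbitrary unconstrained competitor can be replaced by one that satisfies the constraint, at the price of a constant factor in the $L^2$-distance of its gradient from a given matrix. On Whitney balls where the competitor is close both to an affine map and to $u$, we average it. On the remaining balls, whose total volume is controlled by the excess, we approximate $u$ by diffeomorphisms. This uses theorems of geometric topology, which give no estimates. Uniform bounds are recovered by reducing to finitely many local models, a device due to Carleson \cite{Carleson} and Tukia and V\"ais\"al\"a \cite{TV}. Finally, we correct the Jacobian by Moser's flow \cite{Moser}. A bounded density need not be the Jacobian of a bi-Lipschitz map \cite{BK,McM}, so it is essential that ours is smooth at the Whitney scale.

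The comparison maps yield a Caccioppoli inequality, and the excess decay follows by a blow-up in the manner of \cite{Evans}. The pressure never has to be estimated. The dimension bound is obtained through porosity, as in \cite{KM}.

The optimality of the exponent is seen by inserting the profile of \cite{Phillips} into a shear.

\begin{example}\label{ex}
Let $W(x,y,z)=|z|^2+|y_1-x_1|^\alpha$ and
\[
u(x)=x+\phi(x_n)e_1,\qquad \phi(t)=\big(\tfrac{2-\alpha}{2}\,t_+\big)^{\frac{2}{2-\alpha}} .
\]
Then $\det Du=1$ and $\phi'=\phi^{\alpha/2}$. Let $H'(s)=2|s|^{\alpha/2}$. For any Lipschitz map $v=\id+g$ we have
\[
W(x,v,Dv)=n+2\Div g+|Dg|^2+|g^1|^\alpha\ge n+2\Div g+\partial_n\big(H(g^1)\big),
\]
with equality for $v=u$. The integral of the right-hand side depends only on the boundary values. Hence $u$ is a Lipschitz local minimizer for both choices of $\cG$. The set $\Sigma$ is empty, and near $\{x_n=0\}$ the gradient is not H\"older continuous with any exponent larger than $\frac{\alpha}{2-\alpha}$.
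\end{example}

The remaining sections have the following content:
\begin{itemize}
\item Section~\ref{sec_prelim} fixes notation, lists the results that we quote, and shows that $u$ is invertible wherever it is nearly affine;
\item Section~\ref{sec_comp}, the main part, constructs the comparison maps and estimates the error made by freezing the density;
\item Section~\ref{sec_decay} contains the Caccioppoli inequality and the decay of the excess;
\item Section~\ref{sec_proof} completes the proof of Theorem~\ref{thm_main}.
\end{itemize}

\section{Notation and preliminaries}\label{sec_prelim}

Throughout, $n\in\{2,3\}$ and $\beta\coloneqq\frac{\alpha}{2-\alpha}$. We write $B_r(x)$ for open balls, $B_r=B_r(0)$, $tB$ for the concentric dilate of a ball $B$, and $(g)_B=\fint_Bg\dx$. A map $u$ is $K$-bi-Lipschitz if $K^{-1}|x-y|\le|u(x)-u(y)|\le K|x-y|$.

We use the following standard properties of the Brouwer degree. If $u$ is $K$-bi-Lipschitz on $\overline{B_s(x)}$, then $u(B_s(x))$ is open and contains $B_{s/K}(u(x))$, and the degree is constantly $1$ or $-1$ on this set. In the first case $u$ is called orientation-preserving. If $u$ is Lipschitz on $\overline B$ with $\det Du>0$ almost everywhere, then $\deg(u,B,y)$ is the number of preimages of $y$ for almost every $y\notin u(\partial B)$. If $u$ is continuous on $\overline B$ and smooth in $B$ with $\det Du>0$, this holds for every $y\notin u(\partial B)$.

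Two classical results from topology will be needed. An \emph{embedding} of an open set is a continuous injective map, and a \emph{smooth embedding} is a diffeomorphism onto its image.

\begin{theoremA}[\cite{Cernavskii}, {\cite[Theorem 5.1]{EK}}]\label{thm_ext}
Let $U\subset\R^n$ be open and bounded, let $C\subset U$ be compact, and let $h_k\colon U\to\R^n$ be embeddings that converge uniformly to the identity. Then for large $k$ there are homeomorphisms $H_k$ of $\R^n$ such that $H_k=h_k$ on $C$, $H_k=\id$ outside $U$, and $H_k\to\id$ uniformly.
\end{theoremA}

In \cite{EK}, $h_k$ is deformed into an embedding $h_k'$, again close to the identity, which is the identity on a fixed neighborhood of $C$ and equals $h_k$ outside a fixed compact subset of $U$. The form above follows with $H_k=(h_k')^{-1}\circ h_k$.

\begin{theoremA}[\cite{Moise,Munkres,Hamilton}]\label{thm_smooth}
Let $n\le3$, let $U\subset\R^n$ be open, and let $h\colon U\to\R^n$ be an embedding which is a smooth embedding in a neighborhood of a compact, possibly empty, set $C\subset U$. For every $\eps>0$ there is a smooth embedding $g\colon U\to\R^n$ with $g=h$ on $C$ and $|g-h|<\eps$ in $U$.
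\end{theoremA}

This is the relative form of the uniqueness of smooth structures in low dimensions. It combines Moise's piecewise linear approximation theorem (see \cite{Hamilton} for the relative version) with Munkres' smoothing of piecewise differentiable homeomorphisms. For $n=2$ see also \cite{Hatcher}.

Next we recall Bogovski\u{\i}'s solution of the divergence equation, Campanato's criterion, and a standard iteration lemma.

\begin{propositionA}[{\cite[Section III.3]{Galdi}}]\label{prop_bog}
Fix $\omega\in C_c^\infty(B_{1/4})$ with $\int\omega\dx=1$, and let $g\in L^2(B_1)$ have mean zero. Then
\[
X(x)=\int_{B_1}N(x,y)g(y)\,dy,\qquad N(x,y)=(x-y)\int_1^\infty\omega\big(y+s(x-y)\big)s^{n-1}\,ds,
\]
belongs to $W^{1,2}_0(B_1;\R^n)$, and it satisfies $\Div X=g$ and $\|DX\|_{L^2}\le C(n)\|g\|_{L^2}$.
\end{propositionA}

\begin{propositionA}[{\cite[Chapter III]{Giaquinta}}]\label{prop_camp}
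Let $g\in L^2(B_{2R}(x_0))$ satisfy $\fint_{B_s(x)}|g-(g)_{B_s(x)}|^2\le Cs^{2\beta}$ for all $x\in B_R(x_0)$ and $s\le R$. Then $g$ has a representative in $C^{0,\beta}(B_{R/2}(x_0))$.
\end{propositionA}

\begin{lemmaA}[{\cite[Lemma V.3.1]{Giaquinta}}]\label{lem_iter}
Let $\phi\ge0$ be bounded on $[r_1,r_2]$, and let $a,b\ge0$ and $\vartheta\in(0,1)$. If $\phi(\rho)\le\vartheta\phi(\sigma)+a(\sigma-\rho)^{-2}+b$ for all $r_1\le\rho<\sigma\le r_2$, then $\phi(r_1)\le C(\vartheta)\big(a(r_2-r_1)^{-2}+b\big)$.
\end{lemmaA}

Although $\GL$ is not convex, a $C^1$ function on it is Lipschitz on each compact subset $\cK$, with a constant controlled by its $C^1$ norm on a compact neighborhood of $\cK$. Indeed, nearby points are joined by a segment, and for the other pairs the supremum of the function suffices.

Theorem~\ref{thm_main} is local. We therefore fix an open set $\Omega'\Subset\Omega$ and a compact set $\cK_0\subset\cG$ such that $Du\in\cK_0$ almost everywhere in $\Omega'$. In statements about the minimizer, $a\lesssim b$ means $a\le Cb$ with $C$ depending on $n$, $\alpha$, $W$, $\Omega'$, $\cK_0$, $\sup_{\Omega'}|u|$ and the parameters $K$, $\cK$ of the statement, but never on the ball under consideration.

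The minimizer is not assumed to be injective. The next lemma makes up for this.

\begin{lemma}[Local invertibility]\label{lem_inv}
There are $\eps_1,c_1\in(0,1)$, $K\ge1$ and a compact set $\cK_1\subset\cG$, depending only on $n$ and $\cK_0$, with the following property. Suppose that $\overline{B_r(x_0)}\subset\Omega'$ and $|u-\ell|\le\eps r$ in $B_r(x_0)$ for an affine map $\ell$ and some $\eps\le\eps_1$. Then $u$ is $K$-bi-Lipschitz on $\overline{B_{c_1r}(x_0)}$, and $|u-\ell'|\lesssim\eps r$ in $B_r(x_0)$ for an affine map $\ell'$ with $D\ell'\in\cK_1$.
\end{lemma}

\begin{proof}
We may take $x_0=0$ and $r=1$. Since $u$ is Lipschitz, $|D\ell|\lesssim1$. Fix $0\le\zeta\in C_c^\infty(B_1)$ with integral one. Replacing the rows of $Du$ by those of $D\ell$ one at a time and integrating by parts, we get
\[
\Big|\int\zeta\det Du\dx-\det D\ell\Big|\lesssim\eps .
\]
For small $\eps_1$ it follows that $\det D\ell\gtrsim1$, and that $\det D\ell=1+O(\eps)$ if $\cG=\SL$. We set $\ell'(x)=\ell(0)+(\det D\ell)^{-1/n}D\ell\,x$ in that case and $\ell'=\ell$ otherwise.

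By homotopy with $\ell'$, there is $c\gtrsim1$ such that $\deg(u,B_1,y)=1$ for all $y\in B'\coloneqq B_c(u(0))$. Thus every $y\in B'$ has a preimage in $B_1$, and almost every $y\in B'$ has exactly one. The map $u$ is quasiregular and non-constant, hence open by Reshetnyak's theorem \cite[Theorem I.4.1]{Rickman}. If some $y\in B'$ had two preimages, the same would be true on an open set. So $u$ is a quasiconformal homeomorphism of $B_1\cap u^{-1}(B')$ onto $B'$. Its inverse is quasiconformal too, hence a Sobolev map, with the bounded gradient $(Du)^{-1}\circ u^{-1}$. The inverse is therefore Lipschitz on the ball $B'$. Finally, $u(\overline{B_{c_1}})\subset B'$ for small $c_1$.
\end{proof}

\section{The comparison map and the volume constraint}\label{sec_comp}

The following proposition does not involve $W$ or minimality. Up to the end of its proof, $u$ denotes an arbitrary bi-Lipschitz map.

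\begin{proposition}[Comparison map]\label{prop_comp}
Let $K\ge1$ and let $\cK\subset\cG$ be compact. There are a constant $C$ and a compact set $\cK'\subset\cG$, depending only on $n$, $K$ and $\cK$, with the following property. Let $B$ be a ball, $d=\dist(\cdot,\partial B)$, and let $u\colon\overline B\to\R^n$ be $K$-bi-Lipschitz with $Du\in\cG$ almost everywhere. For all $A\in\cK$ and $f\in W^{1,2}(B;\R^n)$ there is a homeomorphism $v\colon\overline B\to u(\overline B)$, smooth in $B$, such that $v=u$ on $\partial B$, $Dv\in\cK'$ in $B$, and
\begin{equation}\label{eq_comp}
\int_B|Dv-A|^2\dx\le C\int_B\Big(|Df-A|^2+\frac{|f-u|^2}{d^2}\Big)\dx .
\end{equation}
\end{proposition}

We prepare the proof with three lemmas. The first one extends a smooth approximation of $u$ over a ball. It is important that the accuracy $\eps'$ does not depend on the derivative bound $\Lambda$.

\begin{lemma}[Extension over one ball]\label{lem_local}
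Let $K\ge1$ and $\kappa,\eps\in(0,1)$. There is $\eps'\in(0,\eps)$, and for each $\Lambda\ge1$ there is $\Lambda'\ge1$, such that the following holds. Let $u\colon B_6\to\R^n$ be $K$-bi-Lipschitz and orientation-preserving. Let $S\subset B_4$, and let $g$ be a smooth map on the open $\kappa$-neighborhood of $S$ which satisfies there
\[
|g-u|\le\eps',\qquad\det Dg>0,\qquad|Dg|+|D^2g|+\frac1{\det Dg}\le\Lambda .
\]
Then there is a smooth map $\bar g\colon B_4\to\R^n$ with $\bar g=g$ on $S$ and
\[
|\bar g-u|\le\eps,\qquad\det D\bar g>0,\qquad|D\bar g|+|D^2\bar g|+\frac1{\det D\bar g}\le\Lambda'\qquad\text{in }B_4 .
\]
\end{lemma}

\begin{proof}
We may assume $u(0)=0$. Fix a grid of closed cubes of diameter $\kappa/4$. Let $C$ be the union of the cubes that meet $S$, and let $U$ be the open $\kappa/4$-neighborhood of $C$. Then $U\subset B_5$ and $g$ is defined on $U$. Only finitely many pairs $(C,U)$ arise, so we may fix one of them. Choose open sets with $C\subset U_1\Subset U_2\Subset U_3\Subset U$. If $S$ is empty, so are all these sets.

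\emph{Step 1: extension without bounds.} We claim that there is $\eps'\in(0,\eps)$ with the following property. If $g$ is smooth on $U$ with $\det Dg>0$ and $|g-u|\le\eps'$, then there is a smooth $\hat g\colon B_6\to\R^n$ with $\det D\hat g>0$, $\hat g=g$ on $U_1$, and $|\hat g-u|\le\eps/2$.

Otherwise there are pairs $(u_k,g_k)$ with $|g_k-u_k|\le1/k$ on $U$ for which no $\hat g$ exists. Along a subsequence, $u_k$ converges uniformly to an orientation-preserving $K$-bi-Lipschitz map $u$.

For large $k$, the map $g_k$ is injective on $U_3$. To see this, fix $s>0$ with $\overline{B_s(x)}\subset U$ for all $x\in U_3$, and let $k>2K/s$. The straight homotopy from $u_k$ to $g_k$ gives $\deg(g_k,B_s(x),g_k(x))=1$. Hence $x$ is the only preimage of $g_k(x)$ in $B_s(x)$. Any other preimage would be within distance $2K/k<s$ of $x$, which is impossible.

Since $u(B_6)\supset B_{1/K}(u(x))$ for $x\in B_5$, the maps $h_k=u^{-1}\circ g_k$ are well-defined embeddings of $U_3$ for large $k$. They converge uniformly to the identity. Theorem~\ref{thm_ext} gives homeomorphisms $H_k\to\id$ with $H_k=h_k$ on $\overline{U_2}$ and $H_k=\id$ outside $U_3$. Then $u\circ H_k$ is an embedding of $B_6$ that equals $g_k$ on $U_2$. By Theorem~\ref{thm_smooth}, there are smooth embeddings $\hat g_k$ of $B_6$ with $\hat g_k=g_k$ on $U_1$ and $\hat g_k\to u$ uniformly. For large $k$ they have degree $1$, hence positive Jacobian, and $|\hat g_k-u_k|\le\eps/2$. This contradiction proves the claim.

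\emph{Step 2: uniform bounds.} Fix $\Lambda$ and a cut-off function $\chi\in C_c^\infty(U_1;[0,1])$ with $\chi=1$ on $C$. By the Arzel\`a--Ascoli theorem, the set of pairs $(u,g)$ that satisfy the hypotheses on $U$ is totally bounded in $C^0(B_6)\times C^1(\overline{U_1})$. Given $\eta>0$, choose from this set a finite $\eta$-net $(u_a,g_a)$, and let $\hat g_a$ be the extensions from Step 1. For a pair $(u,g)$ within distance $\eta$ of $(u_a,g_a)$ we define
\[
\bar g\coloneqq\hat g_a+\chi\,(g-g_a).
\]
Then $\bar g=g$ on $C$, and $|\bar g-u|\le\eps/2+2\eta\le\eps$ for $\eta\le\eps/4$. In $U_1$ we have $\hat g_a=g_a$, and so $|D\bar g-Dg_a|\le C(\chi)\eta$. Hence $\det D\bar g\ge1/(2\Lambda)$ in $U_1$, if $\eta$ is small in terms of $\chi$ and $\Lambda$. We fix such an $\eta$. Outside $U_1$, the map $\bar g$ is one of finitely many maps $\hat g_a$, each of which is smooth with positive Jacobian on $\overline{B_4}$. The first two derivatives of $\chi(g-g_a)$ are bounded in terms of $\chi$ and $\Lambda$. This gives $\Lambda'$.
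\end{proof}

In the next two lemmas, $B=B_1$ and $d(x)=1-|x|$.

\begin{lemma}[Smoothing at the Whitney scale]\label{lem_whitney}
Let $u\colon\overline B\to\R^n$ be $K$-bi-Lipschitz and orientation-preserving, and let $f\in W^{1,2}(B;\R^n)$. There is a homeomorphism $v_1\colon\overline B\to u(\overline B)$, equal to $u$ on $\partial B$ and smooth in $B$ with $\det Dv_1>0$, such that
\begin{gather}
|Dv_1|+d\,|D^2v_1|+\frac1{\det Dv_1}\le C\quad\text{in }B,\label{eq_v1_bounds}\\
\int_B|Dv_1-I|^2\dx\le C\int_B\Big(|Df-I|^2+\frac{|f-u|^2}{d^2}\Big)\dx,\label{eq_v1_energy}
\end{gather}
where $C=C(n,K)$.
\end{lemma}

\begin{proof}
All constants in this proof depend only on $n$ and $K$.

\emph{Step 1: the covering.} By Vitali's lemma, $B$ is covered by balls $D_i=B_{r_i}(x_i)$ with $r_i=d(x_i)/100$ such that the balls $\frac15D_i$ are disjoint. On $10D_i$ we have $90r_i\le d\le110r_i$. If $10D_i$ meets $10D_l$, then $r_i\le2r_l$. Thus each $10D_i$ meets a bounded number of the others. We may therefore split the indices into classes $I_1,\dots,I_m$, with $m=m(n)$, such that the balls $10D_i$ of one class are disjoint. Let $\varphi_l\in C_c^\infty(2D_l)$ be a partition of unity with $|D^k\varphi_l|\le Cr_l^{-k}$ for $k\le2$.

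We set $\eps_m=1/(2K)$ and define $\eps_{m-1},\dots,\eps_0$ backwards by $\eps_j=\eps'/110$. Here $\eps'$ is given by Lemma~\ref{lem_local} for $\kappa=2^{-j-2}$ and $\eps=\eps_{j+1}$.

\emph{Step 2: the good balls.} Put $q=f-\id$ and
\[
e_i^2\coloneqq\fint_{10D_i}\Big(|Df-I|^2+\frac{|f-u|^2}{d^2}\Big)\dx,\qquad g_0\coloneqq\id+\sum_l\varphi_l\,(q)_{2D_l}.
\]
If $2D_l$ meets $2D_i$, then $2D_l\subset10D_i$. With $c_i=(q)_{10D_i}$, Poincar\'e's inequality therefore gives
\begin{equation}\label{eq_g0}
|g_0-\id-c_i|+r_i|Dg_0-I|+r_i^2|D^2g_0|\le Cr_ie_i\qquad\text{in }2D_i ,
\end{equation}
and also $\fint_{10D_i}|u-\id-c_i|^2\dx\le Cr_i^2e_i^2$. Since $u-\id$ is $(K+1)$-Lipschitz, the latter implies
\[
|u-\id-c_i|\le Cr_ie_i^{2/(n+2)}\qquad\text{in }2D_i,\quad\text{provided that }e_i\le1.
\]
Let $I_0=\{i:e_i\le\delta\}$. We fix $\delta=\delta(n,K)\in(0,1)$ so small that
\[
|g_0-u|\le\eps_0d,\qquad\det Dg_0\ge\tfrac12\qquad\text{in }2D_i\text{ for all }i\in I_0 .
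\]

\emph{Step 3: the remaining balls.} For $0\le j\le m$ let $t_j=1+2^{-j}$, and let $O_j$ be the union of the balls $t_jD_i$ with $i\in I_0\cup\dots\cup I_j$. We construct smooth maps $g_j\colon O_j\to\R^n$ with positive Jacobian such that $g_j=g_0$ on $D_i$ for all $i\in I_0$ and
\begin{equation}\label{eq_induction}
|g_j-u|\le\eps_jd,\qquad|Dg_j|+d\,|D^2g_j|+\frac1{\det Dg_j}\le\Lambda_j\qquad\text{in }O_j,
\end{equation}
with $\Lambda_j=\Lambda_j(n,K)$. For $j=0$ this was done in Step 2.

Suppose that $g_j$ is given, and let $O'$ be the union of the balls $t_{j+1}D_l$ with $l\in I_0\cup\dots\cup I_j$. For $i\in I_{j+1}$ put $S_i=O'\cap4D_i$. Each ball of this union that meets $4D_i$ has $r_l\ge r_i/2$. Hence the $2^{-j-2}r_i$-neighborhood of $S_i$ lies in $O_j$. We move $x_i$ to the origin and dilate domain and target by $1/r_i$. By \eqref{eq_induction} and the choice of $\eps_j$, Lemma~\ref{lem_local} then applies to $u$, $S_i$ and $g_j$, with $\Lambda=\Lambda_j$. Scaling back, we obtain a smooth map $\bar g_i$ on $4D_i$ with positive Jacobian which equals $g_j$ on $S_i$ and satisfies
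\[
|\bar g_i-u|\le\eps_{j+1}r_i,\qquad|D\bar g_i|+r_i|D^2\bar g_i|+\frac1{\det D\bar g_i}\le\Lambda' .
\]
We define $g_{j+1}=g_j$ on $O'$ and $g_{j+1}=\bar g_i$ on $t_{j+1}D_i$ for $i\in I_{j+1}$. These open sets cover $O_{j+1}$. The definitions agree on overlaps, because the balls $4D_i$ with $i\in I_{j+1}$ are disjoint. Thus \eqref{eq_induction} holds for $j+1$, with $\Lambda_{j+1}=\max\{\Lambda_j,110\Lambda'\}$.

\emph{Step 4: conclusion.} We have $O_m=B$, and $v_1\coloneqq g_m$ satisfies \eqref{eq_v1_bounds}. From $|v_1-u|\le d/(2K)$ we see that $v_1$ extends continuously by $u$ to $\partial B$, and that $v_1(B)\subset u(B)$. For $y\in u(B)$ we have $\deg(v_1,B,y)=\deg(u,B,y)=1$, so $y$ has exactly one preimage. Hence $v_1$ is a continuous bijection of $\overline B$ onto $u(\overline B)$, and thus a homeomorphism.

If $i\in I_0$, then $|Dv_1-I|\le Ce_i$ in $D_i$ by \eqref{eq_g0}. If $i\notin I_0$, then $|Dv_1-I|\le C\le Ce_i/\delta$ in $D_i$. Therefore $\int_B|Dv_1-I|^2\dx\le C\sum_ie_i^2|D_i|$, and \eqref{eq_v1_energy} follows from the bounded overlap of the balls $10D_i$.
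\end{proof}

It remains to restore the volume constraint.

\begin{lemma}[Correction of the Jacobian]\label{lem_moser}
Let $J$ be a smooth positive function on $B$ with $(J)_B=1$ and $J+1/J+d\,|DJ|\le\Lambda$. There is a homeomorphism $\Psi$ of $\overline B$, smooth in $B$ and equal to the identity on $\partial B$, such that
\[
(J\circ\Psi)\det D\Psi=1,\qquad|D\Psi|\le C,\qquad\int_B|D\Psi-I|^2\dx\le C\int_B|J-1|^2\dx,
\]
where $C=C(n,\Lambda)$.
\end{lemma}

\begin{proof}
Let $X$ be the field from Proposition~\ref{prop_bog} for $g=1-J$. By Hardy's inequality,
\begin{equation}\label{eq_X_L2}
\|DX\|_{L^2}+\|X/d\|_{L^2}\le C\|J-1\|_{L^2}.
\end{equation}
We claim that $X$ is smooth in $B$ and that
\begin{equation}\label{eq_X_pointwise}
|DX|+|X|/d\le C .
\end{equation}

If $N(x,y)\neq0$, then $z=y+s(x-y)\in B_{1/4}$ for some $s\ge1$. Since $x=(1-\frac1s)y+\frac1sz$ and $d$ is concave, we get $d(x)\ge\frac3{4s}$, and hence $|x-y|\le\frac2s\le3d(x)$. Moreover, only $s\le2/|x-y|$ contributes to $N$, so that
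\[
|N(x,y)|\le C|x-y|^{1-n},\qquad|D_xN(x,y)|\le C|x-y|^{-n}.
\]
In particular $|X|\le Cd$.

Now fix $x_0\in B$ and put $d_0=d(x_0)$. Take $\chi\in C_c^\infty(B_{d_0/2}(x_0))$ with $\chi=1$ on $B_{d_0/4}(x_0)$, $0\le\chi\le1$ and $|D\chi|\le C/d_0$. The contribution of $(1-\chi)g$ to $X$ is smooth near $x_0$. Its derivative at $x_0$ is bounded by
\[
C\int_{d_0/4\le|x_0-y|\le3d_0}|x_0-y|^{-n}\,dy\le C .
\]
The contribution of $\chi g$ is
\[
\int(\chi g)(x-h)\,M(x,h)\,dh,\qquad M(x,h)=h\int_1^\infty\omega\big(x+(s-1)h\big)s^{n-1}\,ds .
\]
For $|h|\le2$ we have $|D_x^kM|\le C_k|h|^{1-n}$ for all $k\ge0$, so this contribution is smooth as well. Since $|D(\chi g)|\le C/d_0$, its derivative at $x_0$ is at most $Cd_0^{-1}\int_{|h|\le d_0}|h|^{1-n}\,dh\le C$. This proves \eqref{eq_X_pointwise}.

For $t\in[0,1]$ let $\rho_t=1-t+tJ$ and $Y_t=X/\rho_t$. Then
\[
|DY_t|+|Y_t|/d\le C\big(|DX|+|X|/d\big)\le C .
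\]
Thus $Y_t$, extended by zero, is Lipschitz on $\R^n$. Its flow $\Psi_t$ is uniformly bi-Lipschitz, fixes $\partial B$ pointwise, and is a diffeomorphism of $B$. As $\partial_t\rho_t+\Div(\rho_tY_t)=0$, the quantity $(\rho_t\circ\Psi_t)\det D\Psi_t$ is constant in $t$, and it equals $1$ at $t=0$. We take $\Psi=\Psi_1$. From $\partial_tD\Psi_t=(DY_t\circ\Psi_t)D\Psi_t$ and a change of variables we obtain $\|D\Psi-I\|_{L^2}\le C\sup_t\|DY_t\|_{L^2}$. The last assertion now follows from \eqref{eq_X_L2}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop_comp}]
The statement is invariant under translations and dilations, and we may replace $u$ and $f$ by $A^{-1}u$ and $A^{-1}f$. So let $B=B_1$ and $A=I$, and let $v_1$ be given by Lemma~\ref{lem_whitney}. If $\cG=\GL$, we take $v=v_1$.

If $\cG=\SL$, then $J=\det Dv_1$ satisfies $\int_BJ\dx=|u(B)|=|B|$. By \eqref{eq_v1_bounds}, Lemma~\ref{lem_moser} applies, and $|J-1|\le C|Dv_1-I|$. The map $v=v_1\circ\Psi$ has $\det Dv=1$ and $|Dv|\le C$. Changing variables, we find
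\[
\|Dv-I\|_{L^2}\le C\|(Dv_1-I)\circ\Psi\|_{L^2}+\|D\Psi-I\|_{L^2}\le C\|Dv_1-I\|_{L^2}.
\]
Together with \eqref{eq_v1_energy}, this is \eqref{eq_comp}.
\end{proof}

From now on $u$ is the minimizer again. The following estimate for the frozen density corresponds to the first error estimate in \cite[Section 3]{BCS}.

\begin{lemma}[Error estimate]\label{lem_error}
Let $B=B_r(x_0)$ with $\overline B\subset\Omega'$, let $W_0=W(x_0,u(x_0),\cdot)$, and let $\cK\subset\cG$ be compact. If $v$ is Lipschitz with $v=u$ on $\partial B$ and $Dv\in\cK$ almost everywhere, then
\[
\fint_B\big(W_0(Du)-W_0(Dv)\big)\dx\lesssim r^\alpha\Big(\fint_B|Du-Dv|^2\dx\Big)^{\alpha/2}.
\]
\end{lemma}

\begin{proof}
With $R_x(z)=W_0(z)-W(x,u(x),z)$, the integrand equals
\[
\big[W(x,u,Du)-W(x,v,Dv)\big]+\big[W(x,v,Dv)-W(x,u,Dv)\big]+\big[R_x(Du)-R_x(Dv)\big].
\]
The first bracket has non-positive integral by minimality. The values of $u$ and $v$ lie in a fixed bounded set, so the second bracket is $\lesssim|u-v|^\alpha$ by \eqref{W1}. Since $|u(x)-u(x_0)|\lesssim r$, condition \eqref{W1} also shows that the $C^1$ norm of $R_x$ near $\cK\cup\cK_0$ is $\lesssim r^\alpha$. Hence the third bracket is $\lesssim r^\alpha|Du-Dv|$.

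Let $t^2=\fint_B|Du-Dv|^2\dx$. The inequalities of H\"older and Poincar\'e bound the mean of the last two brackets by a multiple of $(rt)^\alpha+r^\alpha t$. As $t\lesssim1$, the lemma follows.
\end{proof}

\section{Decay estimates for the excess}\label{sec_decay}

Let $K$ be the constant from Lemma~\ref{lem_inv}, and define the excess
\[
\Phi(x,r)\coloneqq\fint_{B_r(x)}\big|Du-(Du)_{B_r(x)}\big|^2\,dy .
\]
The goal of this section is the following estimate.

\begin{proposition}\label{prop_decay}
There is a constant $C_0$, and for each $\theta\in(0,\frac14)$ there is $\eps\in(0,1)$, such that the following holds. If $u$ is $K$-bi-Lipschitz on $\overline{B_r(x)}\subset\Omega'$ and $\Phi(x,r)\le\eps$, then
\[
\Phi(x,\theta r)\le C_0\theta^2\,\Phi(x,r)+\eps^{-1}\theta^{-n}r^{2\beta}.
\]
\end{proposition}

The comparison map enters through the next lemma. It is used there twice: as a competitor for $u$, and, after inversion, to build a test map for \eqref{W2}.

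\begin{lemma}[Caccioppoli inequality]\label{lem_cacc}
Let $u$ be $K$-bi-Lipschitz on $\overline{B_r(x_0)}\subset\Omega'$, and let $\cK\subset\cG$ be compact. For every affine map $\ell$ with $A\coloneqq D\ell\in\cK$,
\[
\fint_{B_{r/2}(x_0)}|Du-A|^2\dx\lesssim\frac1{r^2}\fint_{B_r(x_0)}|u-\ell|^2\dx+r^{2\beta}.
\]
\end{lemma}

\begin{proof}
We take $x_0=0$. Let $r/2\le\rho<\sigma\le r$. Choose a cut-off function $0\le\zeta\le1$ with $\zeta=0$ on $B_\rho$, $\zeta=1$ outside $B_{(\rho+\sigma)/2}$, and $|D\zeta|\le4/(\sigma-\rho)$. We apply Proposition~\ref{prop_comp} on $B_\sigma$ to $f=\ell+\zeta(u-\ell)$. Since $f-u$ vanishes where $d<(\sigma-\rho)/2$, the resulting map $v$ satisfies
\begin{equation}\label{eq_eta}
\int_{B_\sigma}|Dv-A|^2\dx\lesssim\int_{B_\sigma\setminus B_\rho}|Du-A|^2\dx+\frac1{(\sigma-\rho)^2}\int_{B_r}|u-\ell|^2\dx .
\end{equation}
Write $\|g\|^2=\fint_{B_\sigma}|g|^2\dx$, and set $E=\|Du-A\|$ and $\eta=\|Dv-A\|$.

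The map $\psi=v^{-1}\circ u$ is a homeomorphism of $\overline{B_\sigma}$ that fixes the boundary. Its gradient $(Dv\circ\psi)^{-1}Du$ lies in a fixed compact subset of $\cG$. Hence $h=A\psi$ is allowed in \eqref{W2}. Moreover, $|Dh-Du|\lesssim|Dv-A|\circ\psi$, and a change of variables gives
\begin{equation}\label{eq_h}
\|Dh-Du\|\lesssim\eta .
\end{equation}

Let $G(z)=W_0(z)-W_0(A)-DW_0(A)\cdot(z-A)$. For $z,z'$ in a compact subset of $\GL$ we have
\begin{equation}\label{eq_G}
|G(z)-G(z')|\lesssim\big(|z-A|+|z'-A|\big)|z-z'| .
\end{equation}
Indeed, if both matrices are near $A$, this follows from $DG(A)=0$. Otherwise it follows from the Lipschitz continuity of $G$.

The integral of the linear term in $G$ depends only on boundary values. By \eqref{W2}, \eqref{eq_G} and \eqref{eq_h},
\[
\|Dh-A\|^2\lesssim\fint_{B_\sigma}G(Dh)\dx\le\fint_{B_\sigma}G(Du)\dx+C\eta(E+\eta).
\]
By Lemma~\ref{lem_error} and \eqref{eq_G},
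\[
\fint_{B_\sigma}G(Du)\dx\le\fint_{B_\sigma}G(Dv)\dx+Cr^\alpha(E+\eta)^\alpha\le C\eta^2+Cr^\alpha(E+\eta)^\alpha .
\]
Using \eqref{eq_h} once more, we arrive at $E^2\lesssim\eta(E+\eta)+r^\alpha(E+\eta)^\alpha$. Young's inequality with the exponents $\frac2\alpha$ and $\frac2{2-\alpha}$ allows us to absorb $E$, and we get $E^2\lesssim\eta^2+r^{2\beta}$.

With $\phi(s)=\int_{B_s}|Du-A|^2\dx$ and \eqref{eq_eta}, this yields
\[
\phi(\rho)\le C\big(\phi(\sigma)-\phi(\rho)\big)+\frac{C}{(\sigma-\rho)^2}\int_{B_r}|u-\ell|^2\dx+Cr^{n+2\beta}.
\]
We add $C\phi(\rho)$ to both sides, divide by $C+1$, and apply Lemma~\ref{lem_iter}.
\end{proof}

We also need interior estimates for the linearized problem, which is a Stokes system in the incompressible case. Call a vector field \emph{admissible} if it is divergence-free in the case $\cG=\SL$. In the case $\cG=\GL$, every field is admissible.

\begin{lemma}\label{lem_linear}
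Let $\cB$ be a bilinear form on matrices with $|\cB|\le\Lambda$, and let $w\in W^{1,2}(B_1;\R^n)$ be admissible. Suppose that
\begin{equation}\label{eq_linear}
\int_{B_1}\cB[D\varphi,D\varphi]\dx\ge\frac1\Lambda\int_{B_1}|D\varphi|^2\dx,\qquad\int_{B_1}\cB[Dw,D\varphi]\dx=0
\end{equation}
for all admissible $\varphi\in C_c^\infty(B_1;\R^n)$. Then $w$ is smooth in $B_1$, and $\sup_{B_{1/2}}|D^2w|\le C(n,\Lambda)\|w\|_{L^2(B_1)}$.
\end{lemma}

\begin{proof}
For $0<\rho<\sigma<1$ take $\zeta\in C_c^\infty(B_\sigma;[0,1])$ with $\zeta=1$ on $B_\rho$ and $|D\zeta|\le2/(\sigma-\rho)$. If $\cG=\SL$, then $D\zeta\cdot w$ has mean zero. Proposition~\ref{prop_bog} then gives $b\in W^{1,2}_0(B_\sigma;\R^n)$ with $\Div b=-D\zeta\cdot w$ and $\|Db\|_{L^2}\le C(\sigma-\rho)^{-1}\|w\|_{L^2(B_\sigma)}$. If $\cG=\GL$, let $b=0$.

The field $\varphi=\zeta w+b$ is admissible, and by mollification it can be used in \eqref{eq_linear}. This gives $\|D\varphi\|_{L^2}^2\le\Lambda\int\cB[D\varphi-Dw,D\varphi]\dx$. Consequently,
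\[
\int_{B_\rho}|Dw|^2\dx\le C\int_{B_\sigma}|D\varphi-Dw|^2\dx\le C\int_{B_\sigma\setminus B_\rho}|Dw|^2\dx+\frac C{(\sigma-\rho)^2}\int_{B_\sigma}|w|^2\dx .
\]
As in the previous proof, Lemma~\ref{lem_iter} removes the first term on the right. Difference quotients of $w$ are admissible solutions on smaller balls. Applying the estimate to them repeatedly, we bound every $W^{k,2}$ norm of $w$ on smaller balls by $\|w\|_{L^2(B_1)}$. The Sobolev embedding concludes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop_decay}]
Since $\Phi(x,\theta r)\le\theta^{-n}\Phi(x,r)$, the estimate is trivial if $r^{2\beta}\ge\eps\Phi(x,r)$. Fix $\theta$, and suppose that the assertion fails for every $\eps$, with a constant $C_0$ to be determined. Then there are balls $\overline{B_{r_k}(x_k)}\subset\Omega'$ on which $u$ is $K$-bi-Lipschitz and such that
\begin{equation}\label{eq_contra}
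\lambda_k^2\coloneqq\Phi(x_k,r_k)\to0,\qquad\frac{r_k^\beta}{\lambda_k}\to0,\qquad\Phi(x_k,\theta r_k)>C_0\theta^2\lambda_k^2 .
\end{equation}

\emph{Step 1: blow-up.} Let $u_k(x)=\big(u(x_k+r_kx)-u(x_k)\big)/r_k$ on $\overline{B_1}$. Some value $A_k\in\cK_0$ of $Du_k$ is within distance $\lambda_k$ of $(Du_k)_{B_1}$, and then $\fint_{B_1}|Du_k-A_k|^2\dx\le2\lambda_k^2$. We define $\hat u_k$ and $w_k$ by
\[
u_k=b_k+A_k\hat u_k,\qquad\hat u_k=\id+\lambda_kw_k,\qquad b_k=(u_k)_{B_1}.
\]
Then $w_k$ has mean zero and $\|w_k\|_{W^{1,2}(B_1)}\lesssim1$. Along a subsequence, $x_k\to x_\infty\in\overline{\Omega'}$, $A_k\to A\in\cK_0$, and $w_k\to w$ weakly in $W^{1,2}$ and strongly in $L^2$. The maps $\hat u_k$ are uniformly Lipschitz, so they converge to the identity uniformly. If $\cG=\SL$, then $\det(I+\lambda_kDw_k)=1$ and $\lambda_k|Dw_k|\lesssim1$ imply $|\Div w_k|\lesssim\lambda_k|Dw_k|^2$. Thus $w$ is admissible.

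Let $W_k=W(x_k,u(x_k),\cdot)$, and define
\begin{align*}
G_k(P)&=W_k(A_kP)-W_k(A_k)-DW_k(A_k)\cdot(A_kP-A_k),\\
\cB[P,P']&=D_z^2W(x_\infty,u(x_\infty),A)[AP,AP'].
\end{align*}
The functions $G_k$ converge in $C^2$ on compact subsets of $\GL$, with $DG_k(I)=0$ and $D^2G_k(I)\to\cB$. Hence
\[
\big|\lambda_k^{-1}DG_k(D\hat u_k)-D^2G_k(I)Dw_k\big|\le\varpi(\lambda_k|Dw_k|)\,|Dw_k|
\]
for a bounded function $\varpi$ with $\varpi(0+)=0$. The right-hand side is bounded in $L^2$ and tends to zero in $L^1$. Therefore
\begin{equation}\label{eq_weak}
\lambda_k^{-1}DG_k(D\hat u_k)\rightharpoonup\cB[Dw,\cdot\,]\qquad\text{weakly in }L^2(B_1).
\end{equation}

\emph{Step 2: the limit system.} Let $\varphi\in C_c^\infty(B_1;\R^n)$ be admissible, and let $T_t$ be its flow. Then $DT_t\in\cG$ and $DT_t=I+tD\varphi+O(t^2)$. We use $h=AT_t$ in \eqref{W2} at the point $(x_\infty,u(x_\infty))$, divide by $t^2$ and let $t\to0$. This gives the first condition in \eqref{eq_linear}, with $\Lambda\lesssim1$.

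For the second condition, fix $\tau\in\R$ and put
\[
t=\tau\lambda_k,\qquad\hat v_k=T_t\circ\hat u_k,\qquad v_k=b_k+A_k\hat v_k .
\]
For large $k$, the set $\hat u_k(\partial B_1)$ misses the support of $\varphi$, so $v_k=u_k$ on $\partial B_1$. Also, $Dv_k$ lies in a fixed compact subset of $\cG$, and
\[
D\hat v_k-D\hat u_k=t\,(D\varphi\circ\hat u_k)D\hat u_k+O(t^2)
\]
uniformly. By Lemma~\ref{lem_error}, rescaled to $B_1$, and by Taylor's formula,
\begin{align*}
-C_\varphi r_k^\alpha|t|^\alpha&\le\int_{B_1}\big(G_k(D\hat v_k)-G_k(D\hat u_k)\big)\dx\\
&\le t\int_{B_1}DG_k(D\hat u_k)\cdot\big((D\varphi\circ\hat u_k)D\hat u_k\big)\dx+C_\varphi t^2 .
\end{align*}
We divide by $\lambda_k^2$. The left-hand side then tends to zero, because
\[
r_k^\alpha\lambda_k^{\alpha-2}=\big(r_k^\beta/\lambda_k\big)^{2-\alpha}\to0 .
\]
Moreover, $(D\varphi\circ\hat u_k)D\hat u_k\to D\varphi$ strongly in $L^2$. With \eqref{eq_weak} we obtain
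\[
0\le\tau\int_{B_1}\cB[Dw,D\varphi]\dx+C_\varphi\tau^2\qquad\text{for all }\tau\in\R,
\]
so the integral vanishes. Lemma~\ref{lem_linear} now shows that $w$ is smooth, with $|D^2w|\lesssim1$ in $B_{1/2}$.

\emph{Step 3: conclusion.} Since $w$ is admissible, the matrix $A_k'=A_k\exp(\lambda_kDw(0))$ belongs to $\cG$. For large $k$ it lies in a fixed compact neighborhood of $\cK_0$ in $\cG$. With $\ell_k(x)=b_k+\lambda_kA_kw(0)+A_k'x$ we have
\[
\lambda_k^{-1}(u_k-\ell_k)\to A\big(w-w(0)-Dw(0)x\big)\qquad\text{in }L^2(B_1),
\]
and the limit is $\lesssim\theta^2$ in modulus on $B_{2\theta}$. Lemma~\ref{lem_cacc} on $B_{2\theta r_k}(x_k)$ gives
\[
\Phi(x_k,\theta r_k)\le\fint_{B_\theta}|Du_k-A_k'|^2\dx\lesssim\theta^{-2}\fint_{B_{2\theta}}|u_k-\ell_k|^2\dx+r_k^{2\beta}.
\]
Hence $\limsup_k\lambda_k^{-2}\Phi(x_k,\theta r_k)\le C_1\theta^2$, where $C_1$ depends neither on $\theta$ nor on $C_0$. For $C_0=2C_1$ this contradicts \eqref{eq_contra}.
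\end{proof}

\section{Proof of the regularity result}\label{sec_proof}

It remains to iterate the decay estimate and to locate balls on which the iteration can start.

\begin{proof}[Proof of Theorem~\ref{thm_main}]
\emph{Step 1: a regularity criterion.} We claim that there are $\eps_*,r_*>0$ with the following property. If $\overline{B_r(x_0)}\subset\Omega'$, $r\le r_*$, and
\begin{equation}\label{eq_flat}
|u-\ell|\le\eps_*r\quad\text{in }B_r(x_0)\qquad\text{for some affine map }\ell,
\end{equation}
then $u\in C^{1,\beta}(B_{c_1r/8}(x_0))$.

Since $\beta<1$, we can fix $\theta\in(0,\frac14)$ with $C_0\theta^2\le\frac12\theta^{2\beta}$. Let $\eps$ be the corresponding constant in Proposition~\ref{prop_decay}. Assume $\eps_*\le\eps_1$ and put $R=c_1r/4$. By Lemma~\ref{lem_inv}, $u$ is $K$-bi-Lipschitz on $\overline{B_{4R}(x_0)}$. Lemma~\ref{lem_cacc}, applied on this ball with the map $\ell'$ of Lemma~\ref{lem_inv}, shows that
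\[
\Phi(x,R)\le2^n\fint_{B_{2R}(x_0)}|Du-D\ell'|^2\,dy\lesssim\eps_*^2+r_*^{2\beta}\qquad\text{for all }x\in B_R(x_0).
\]
We choose $\eps_*$ and $r_*$ so small that $\Phi(x,R)\le\eps$ and $\eps^{-1}\theta^{-n}r_*^{2\beta}\le\frac12\eps\theta^{2\beta}$. Proposition~\ref{prop_decay} then gives, by induction,
\[
\Phi(x,\theta^jR)\le\eps\,\theta^{2\beta j}\qquad\text{for all }j\ge0 .
\]
Thus $\Phi(x,s)\le C(s/R)^{2\beta}$ for all $s\le R$ and $x\in B_R(x_0)$, and Proposition~\ref{prop_camp} proves the claim.

\emph{Step 2: the regular set.} If $u$ is differentiable at $x_0\in\Omega'$, then \eqref{eq_flat} holds for all small $r$. So $u$ is of class $C^{1,\beta}$ near $x_0$. As $\Omega'\Subset\Omega$ was arbitrary, $\Omega\setminus\Sigma$ is open and $u\in C^{1,\beta}_{\rm loc}(\Omega\setminus\Sigma;\R^n)$.

\emph{Step 3: the size of the singular set.} There is $c>0$ such that every ball $\overline{B_s(x)}\subset\Omega'$ contains a ball $B_r(x_0)$ with $r\ge cs$ on which \eqref{eq_flat} holds. If not, rescaling would give uniformly Lipschitz maps on $B_1$, vanishing at the origin, such that the $k$-th map satisfies \eqref{eq_flat} on no ball of radius at least $1/k$. A subsequence converges uniformly. By Rademacher's theorem, the limit satisfies \eqref{eq_flat} with $\eps_*/2$ on some ball. For large $k$ this is a contradiction.

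By Step 1, every such ball with $s\le r_*$ contains a ball of radius $cc_1s/8$ that does not meet $\Sigma$. Let $\Omega''\Subset\Omega'$. Then there is an integer $M\ge2$ with the following property: if a sufficiently small cube meets $\Omega''$ and is divided into $M^n$ congruent subcubes, then one of them misses $\Sigma$. Repeating the subdivision, we cover $\Sigma\cap\Omega''$ by $C(M^n-1)^j$ cubes of side at most $M^{-j}$, for every $j$. Therefore
\[
\dim_{\mathcal H}(\Sigma\cap\Omega'')\le\frac{\log(M^n-1)}{\log M}<n .\qedhere
\]
\end{proof}

\end{document}
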